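# Strategy-proof and Envy-free House Allocation Can Be Asymptotically Efficient

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the assignment of $n$ indivisible objects to $n$ agents who report strict rankings. Strategy-proofness and envy-freeness are known to conflict with even minimal efficiency requirements. The mechanisms known to satisfy both axioms stay close to equal division, and leave every agent with expected rank at least $n/4$ at every profile.

We show that this inefficiency can be confined to a vanishing fraction of profiles. We construct anonymous and neutral mechanisms that are exactly strategy-proof and exactly envy-free on the full domain, and that always assign every object. At almost every profile, they give every agent one of her $o(n)$ best objects with probability $1-o(1)$. The same holds with high probability in logit and probit markets with arbitrary bounded utilities unknown to the designer. With many copies of a few object types, an arbitrarily small idiosyncratic taste for individual copies makes the two axioms compatible with approximating the Probabilistic Serial outcome. The mechanisms are built from multilateral exchanges whose volumes are determinants.

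## 1 Introduction

A designer who allocates houses or school seats by lottery would like truthful reporting to be a dominant strategy, nobody to prefer another participant's lottery, and the outcome to be efficient. Each of the two standard mechanisms gives up one of these goals. Random Serial Dictatorship (RSD) is strategy-proof and ex-post efficient, but creates envy. Probabilistic Serial (PS) is envy-free and ordinally efficient, but can be manipulated (Bogomolnaia and Moulin, 2001).

The remaining option is to insist on strategy-proofness and envy-freeness, and to ask how much efficiency survives. The answers so far have been discouraging. Nesterov (2017) ruled out ex-post efficiency. Shende and Purohit (2023) showed that agents with distinct first choices cannot always be given those choices. Basteck and Ehlers (2023) showed that they cannot even be guaranteed those choices with probability above $2/n$.

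The known constructions are consistent with this picture. The Pairwise Exchange mechanisms of Shende and Purohit and the Random-Dictatorship-cum-Equal-Division mechanism of Basteck and Ehlers both improve on equal division. However, neither ever gives an agent an object with probability above $2/n$. An agent therefore receives one of her best $\varepsilon n$ objects with probability at most $2\varepsilon$, whatever the profile.

The impossibility proofs use specially constructed profiles, while the known mechanisms are inefficient nearly everywhere. Must a strategy-proof and envy-free mechanism also perform badly in a typical large market?

### 1.1 Our Contributions

We answer this question in the negative. Theorem 1 gives mechanisms that satisfy both axioms at every profile and, with probability tending to one in a broad class of random utility markets, place every agent near the top of her list. The mechanisms do not know the underlying utilities. Randomness of preferences is used only to evaluate efficiency.

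Theorem 1 follows from an approximation result. For every $q$, running PS on a random sample of $q$ objects can be approximated arbitrarily well in these markets by an exactly strategy-proof and envy-free mechanism (Theorem 2). We also draw consequences for the large-market settings of Che and Kojima (2010) and Che and Tercieux (2018).

The construction, in Section 4, has to overcome a rigid constraint. If two agents rank the same set $S$ above everything else, the axioms force them to receive $S$ with the same probability. Neither can change that probability while keeping $S$ on top. These equalities must hold together with exact market clearing. We satisfy both requirements using Cramer's rule, and show that the resulting exchanges can reproduce PS near a given distribution of preferences. The choice among exchanges is then based on the reports of agents who do not take part in them.

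### 1.2 Other Related Work

Earlier large-market results weaken at least one of the two axioms. Che and Kojima (2010) and Liu and Pycia (2016) show that RSD and PS become equivalent in large markets, so that each acquires its missing property in the limit. Azevedo and Budish (2019) derive approximate incentive compatibility from envy-freeness. Kojima and Manea (2010) and Nguyen (2026) show that truth-telling is exactly optimal under PS when each object has enough copies, but the number needed depends on the agent's cardinal utilities. Echenique, Erlanson and Vakarova (2026) obtain exact efficiency with approximate fairness and incentives near a known limit economy. In fair division with random additive values, Halpern, Psomas and Zhang (2026) give truthful mechanisms that are envy-free with high probability. We require both axioms for all reports and all utility representations. Revisiting an impossibility under noisy preferences is in the spirit of Xia (2020).

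Several of our tools are standard. Greedy allocations from submodular functions go back to Edmonds (1970) and Shapley (1971). Nissim, Smorodinsky and Tennenholtz (2012) obtain exact truthfulness by mixing a mechanism on which each agent has little influence with a strictly truthful one. Our strictly truthful component is a Pairwise Exchange mechanism. Using some agents' reports to set the terms for others is familiar from random sampling auctions (Goldberg, Hartline and Wright, 2001).

## 2 Preliminaries

### 2.1 Model and Notation

There is a set $N$ of agents and a set $O$ of objects, with $|N|=|O|=n$. Agent $i$ reports a strict ranking $\succ_i$ of $O$. A *mechanism* maps each profile to a doubly stochastic matrix $P$, whose row $P_i$ is the lottery of agent $i$.

For a vector $x$, we write $x(S)=\sum_{a\in S}x_a$. The norm $\|\cdot\|$ is always the $\ell_1$ norm, and $e_a$ is a unit vector. A *top set* of a ranking consists of its $s$ best objects, for some $s\ge0$.

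For a set $X$ of objects, $\Delta(X)$ is the set of probability distributions over rankings of $X$. For $\nu\in\Delta(X)$, we write $\nu[S]$ for the probability that $S$ is a top set. A subscript $M\subseteq X$ on a ranking or a distribution denotes its restriction to $M$. Given a profile, $\nu_X$ is the empirical distribution of the agents' rankings of $X$.

### 2.2 Properties of Mechanisms

**Incentives.** A mechanism is *strategy-proof* if no agent, at any profile, can increase her probability of receiving an object in a top set of her true ranking by changing her report.

**Fairness.** A mechanism is *envy-free* if, at every profile, $P_i(S)\ge P_j(S)$ for all agents $i,j$ and all top sets $S$ of $\succ_i$.

These are the usual stochastic dominance notions.

**Symmetry.** A mechanism is *anonymous* if it commutes with renaming agents, and *neutral* if it commutes with renaming objects.

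### 2.3 Random Utility Markets

Throughout, we fix a distribution function $F$ whose density is positive and real-analytic on $\mathbb R$. The normal (probit) and Gumbel (logit) distributions qualify.

In a *$B$-bounded market*, agent $i$ ranks objects in decreasing order of the scores
$$v_{ia}=u_{ia}+\xi_{ia}.$$
Here $(u_{ia})$ is an arbitrary matrix with entries in $[-B,B]$, and the $\xi_{ia}$ are independent draws from $F$. The matrix can encode any pattern of common quality and heterogeneous taste. Since $B$ is arbitrary, the noise can be as small as we like relative to the utilities.

Given $B$, each $u\in[-B,B]^X$ induces a distribution over rankings of $X$ in this way. Let $\mathcal M(X)\subseteq\Delta(X)$ be the convex hull of these distributions. It is compact, and its members have full support. Relabeling or restricting a member gives another distribution of the same kind.

In a $B$-bounded market, $\mathbb E\nu_X\in\mathcal M(X)$. Hoeffding's inequality and a union bound show that, for fixed $k$ and $\zeta>0$, there is $c>0$ such that for all large $n$,
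$$\Pr\big[\|\nu_X-\mathbb E\nu_X\|\le\zeta\text{ for all }X\subseteq O\text{ with }|X|=k\big]\ge1-e^{-cn}.\tag{1}$$

## 3 A Possibility Result

**Theorem 1.** *There is a sequence $(\varphi_n)$ of anonymous, neutral, strategy-proof and envy-free mechanisms, depending only on $F$, with the following property. For all $B$ and $\varepsilon>0$, uniformly over $B$-bounded markets of size $n$,*
$$\Pr\big[\text{every agent receives one of her }\varepsilon n\text{ best objects with probability at least }1-\varepsilon\big]\longrightarrow1.$$

The outer probability is over the profile, and the inner one is over the mechanism's lottery. When $u=0$, the profile is uniformly distributed.

**Corollary 1.** *There are anonymous, neutral, strategy-proof and envy-free mechanisms under which, at all but a vanishing fraction of profiles, every agent has expected rank $o(n)$.*

We derive Theorem 1 by approximating a version of PS. Consider a unit mass of agents with rankings distributed as $\nu\in\Delta(M)$, and positive supplies $(s_a)_{a\in M}$ summing to one. During the time interval $[0,1]$, each agent eats her best remaining object at unit speed. Let $t_a$ be the time at which $a$ runs out. An agent with ranking $\succ$ receives the amount
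$$\Big(t_a-\max_{b\succ a}t_b\Big)_+\tag{2}$$
of $a$, where the maximum over the empty set is zero. We prove the following standard fact in Appendix A.

**Lemma 1.** *The run-out times are continuous in $\nu$ and in the supplies.*

**Definition (Sampled PS).** The mechanism $\mathrm{PS}^q$ averages, over all $q$-element sets $M\subseteq O$, the lotteries (2) for the distribution $\nu_M$ and supplies $1/q$.

Its outcome is doubly stochastic, because each object is sampled with probability $q/n$ and is then given out in total amount $n/q$.

**Theorem 2.** *For all $B$, $q$ and $\varepsilon>0$, there is $c>0$ such that the following holds for all large $n$. Some anonymous, neutral, strategy-proof and envy-free mechanism $\varphi$ satisfies, in every $B$-bounded market,*
$$\Pr\Big[\max_i\|\varphi_i-\mathrm{PS}^q_i\|\le\varepsilon\Big]\ge1-e^{-cn}.$$

We prove Theorem 2 in Section 4.

*Proof of Theorem 1.* First fix $B$ and $\varepsilon\in(0,1/2)$. Choose $\tau$ with $1-F(\tau-B)\le\varepsilon/2$, and put $\alpha=1-F(\tau+B)>0$. The top set $S_i=\{a:v_{ia}>\tau\}$ contains the objects independently, each with probability between $\alpha$ and $\varepsilon/2$. Choose $q$ with $(1-\alpha)^{\varepsilon q}\le\varepsilon$.

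For a $q$-set $M$, let $L_M$ consist of the objects that run out after time $1-\varepsilon$ under the deterministic distribution $\mathbb E\nu_M$. Only $1-\varepsilon$ units have been eaten by then, so $|L_M|\ge\varepsilon q$. Outside an event of exponentially small probability, the following statements hold for all $i$ and $M$.

1. $|S_i|\le\varepsilon n$, by Hoeffding's inequality.
2. Under $\nu_M$, the objects of $L_M$ last until time $1-2\varepsilon$, by (1) and Lemma 1.
3. $S_i$ meets $L_M$ for at least a fraction $1-2\varepsilon$ of the sets $M$. The expected fraction is at least $1-\varepsilon$, and changing one score changes it by at most $q/n$, so the bounded differences inequality applies.

Given $M$, agent $i$ receives an object of $S_i$ with probability $\max_{a\in S_i\cap M}t_a$. Hence $\mathrm{PS}^q_i(S_i)\ge1-4\varepsilon$. With high probability, the mechanism of Theorem 2 therefore gives every agent $i$ the set $S_i$ with probability at least $1-5\varepsilon$.

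Finally, for each integer $m\ge3$, choose $n_m$ so that the construction with $B=m$ and $\varepsilon=1/m$ fails with probability at most $1/m$ for all $n\ge n_m$. We may take $n_m$ strictly increasing. Use this construction for $n_m\le n<n_{m+1}$, and equal division for $n<n_3$. ∎

In Theorem 1, the unbounded support of the noise is what makes it feasible for everyone to be near the top. The next two corollaries, proved in Appendix C, show that the construction is also useful when desirable objects must be rationed and when shocks are bounded.

For the first, suppose that there are $T$ object types with $n/T$ objects each, and that each agent has an arbitrary strict ranking of the types. Let her score for $a$ be minus the rank of its type, plus $\sigma\xi_{ia}$.

**Corollary 2.** *For all $T$ and $\varepsilon>0$, there is $\sigma_0>0$ with the following property. For each $\sigma\in(0,\sigma_0]$ and all large multiples $n$ of $T$, there is a strategy-proof and envy-free mechanism such that, with probability at least $1-\varepsilon$, every agent's lottery over types is within $\varepsilon$ of her PS lottery in the market with identical copies.*

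For the second, consider the model of Che and Tercieux (2018). Agent $i$ has payoff $U(w_a,\xi_{ia})$ from $a$, where $w_a\in[0,1]$ is a common value and the shocks are now independent and uniform on $[0,1]$. The function $U$ is continuous, and strictly increasing in the shock. No assignment has average payoff above $\frac1n\sum_aU(w_a,1)$. They show that Pareto efficient mechanisms attain this bound in the limit.

**Corollary 3.** *If the designer knows the order of the common values, there are strategy-proof and envy-free mechanisms with expected average payoff $\frac1n\sum_aU(w_a,1)-o(1)$.*

## 4 Determinantal Exchange Mechanisms

### 4.1 Menu Representation

Let $X$ be a set of $k\ge2$ objects, and let $g$ be a real function on its subsets with $g(\emptyset)=0$. For a ranking $\succ$ and a distribution $\nu\in\Delta(X)$, define
$$x(g,\succ)_a=g(\{b:b\succeq a\})-g(\{b:b\succ a\}),\qquad \bar x(g,\nu)=\sum_{\succ}\nu(\succ)\,x(g,\succ).$$
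Both vectors are linear in $g$. For distinct $a,b\notin S$, we call $g(S+a)-g(S)$ a *marginal* of $g$, and
$$g(S+a)+g(S+b)-g(S)-g(S+a+b)$$
a *curvature* of $g$.

A *menu* is such a function with $g(X)=1$ and nonnegative marginals and curvatures. For a menu, $x(g,\succ)$ is a lottery, and $g(S)$ is the probability of $S$ that an agent obtains by ranking $S$ on top.

**Lemma 2.** *Suppose all curvatures of $g$ are at least $\gamma\ge0$. Then $x(g,\succ)(S)=g(S)$ if $S$ is a top set of $\succ$, and $x(g,\succ)(S)\le g(S)-\gamma$ otherwise.*

*Proof.* The first claim follows by telescoping. For the second, let $A_a$ be the set of objects ranked above $a$. Adding an object to a set lowers the marginal of $a$ by at least $\gamma$, so
$$x(g,\succ)_a\le g((A_a\cap S)+a)-g(A_a\cap S)-\gamma|A_a\setminus S|.$$
Sum over $a\in S$. The differences telescope to $g(S)$, and some $A_a\setminus S$ is nonempty. ∎

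We now let the menu depend on the distribution of reports.

**Definition.** A function $G(S;\nu)$ is *outsider-determined* if $G(S;\nu)=G(S;\nu')$ whenever $\nu$ and $\nu'$ agree on all rankings for which $S$ is not a top set. It is a *regular menu rule* if, in addition:

1. it is continuous in $\nu$;
2. for some $\gamma>0$, every $G(\cdot;\nu)$ is a menu with all curvatures at least $\gamma$;
3. it clears the market, that is, $\bar x(G(\cdot;\nu),\nu)_a=1/k$ for all $a$ and $\nu$.

**Lemma 3.** *Let $G$ be a regular menu rule on $X\subseteq O$. Give agent $i$ the lottery $P^X_i=x(G(\cdot;\nu_X),(\succ_i)_X)$. Then each object of $X$ is given out in total amount $n/k$, and no agent envies another. If $n$ exceeds a threshold depending only on $G$, no agent can gain by misreporting.*

*Proof.* The first claim is market clearing. A top set of $\succ_i$ intersects $X$ in a top set $S$ of $(\succ_i)_X$. Lemma 2 gives $P^X_j(S)\le G(S;\nu_X)=P^X_i(S)$, so there is no envy.

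Suppose a misreport by $i$ changes $\nu_X$ to $\nu'$. If $S$ is a top set of her new ranking of $X$, she receives $S$ with probability $G(S;\nu')=G(S;\nu_X)$, because $G$ is outsider-determined. Otherwise she receives it with probability at most $G(S;\nu')-\gamma$. Since $\|\nu'-\nu_X\|\le2/n$ and $G$ is uniformly continuous, this is at most $G(S;\nu_X)$ for large $n$. ∎

For an example, let $b(S)$ be the probability that $S$ meets a uniformly random pair of objects of $X$. Put
$$G^0(S;\nu)=\frac{|S|}k+\frac14\sum_\succ\nu(\succ)\big(b(S)-x(b,\succ)(S)\big).$$
This is a Pairwise Exchange mechanism with linear scores, written as a menu rule. It clears the market. It is outsider-determined because the summand vanishes when $S$ is a top set. The marginals of $b$ lie in $[0,2/k]$ and its curvatures equal $1/\binom k2$, so
$$G^0\text{ has marginals at least }\frac1{2k}\text{ and curvatures at least }\frac1{2k^2}.\tag{3}$$

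PS also has a menu. With equal supplies on $M$, the function
$$\pi(S;\nu)=\max_{a\in S}t_a(\nu)$$
is a menu that induces the lotteries (2). It is continuous in $\nu$ and clears the market, but in general it is not outsider-determined. Our task is to repair this.

### 4.2 Exchanges on Antichains

Let $Y=\{1,\dots,h\}$ with $h\ge4$ even. Let $Z\subseteq\mathbb R^Y$ be the space of vectors whose coordinates sum to zero.

**Definition.** An *exchange rule* on $Y$ is a continuous, outsider-determined function $E(S;\nu)$ that vanishes at $S=\emptyset$ and $S=Y$, and satisfies $\bar x(E(\cdot;\nu),\nu)=0$ for every $\nu\in\Delta(Y)$.

Exchange rules form a vector space. We impose no condition on their marginals or curvatures.

For $\emptyset\ne S\ne Y$, let
$$V_S(\nu)=\sum_{\succ:\ S\text{ is a top set}}\nu(\succ)\,\big(e_{\text{worst object in }S}-e_{\text{best object outside }S}\big)\in Z.$$
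This is the change in aggregate demand caused by raising $g(S)$ by one unit. If $g$ vanishes at $\emptyset$ and $Y$, then
$$\bar x(g,\nu)=\sum_{\emptyset\ne S\ne Y}g(S)V_S(\nu).$$

An *antichain* is a family of sets none of which contains another. The next lemma is the source of all our exchanges.

**Lemma 4.** *Let $S_0,\dots,S_{h-1}$ be an antichain of $h$ subsets of $Y$. Identify $Z$ with $\mathbb R^{h-1}$ and put*
$$E(S_l;\nu)=(-1)^l\det\big(V_{S_m}(\nu):m\ne l\big),$$
*with $E(S;\nu)=0$ for all other $S$. Then $E$ is an exchange rule.*

*Proof.* Cramer's identity for $h$ vectors in dimension $h-1$ gives $\sum_lE(S_l;\nu)V_{S_l}(\nu)=0$. The value $E(S_l;\nu)$ depends only on the masses of rankings that have some $S_m$, $m\ne l$, as a top set. Top sets are nested, so none of these rankings has $S_l$ as a top set. ∎

We will need exchanges in which certain agents never trade. Let $\mathcal P$ consist of the sets $\{1,\dots,s\}$, for $0\le s\le h$, and their complements. These are the top sets of the ranking $1\succ\dots\succ h$ and of its reverse. An exchange rule *avoids* $\mathcal P$ if $E(S;\nu)=0$ for all $S\in\mathcal P$ and all $\nu$.

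For each $a\in Y$, consider the family of $h/2$-element sets that contain $a$, and the family of those that omit $a$. Call $\mu\in\Delta(Y)$ *spanning* if, in each of these $2h$ families, the vectors $V_S(\mu)$ with $S\notin\mathcal P$ span $Z$.

**Lemma 5.** *Let $\mu$ be spanning. Suppose $g$ vanishes on $\mathcal P$ and $\bar x(g,\mu)=0$. Then $g=E(\cdot;\mu)$ for an exchange rule $E$ that avoids $\mathcal P$.*

*Proof.* Let $\mathcal L$ be the family of $h/2$-element sets outside $\mathcal P$. Take $S_0\notin\mathcal P\cup\mathcal L$. If $|S_0|<h/2$, choose $a\in S_0$ and consider the members of $\mathcal L$ that omit $a$. If $|S_0|>h/2$, choose $a\notin S_0$ and consider those that contain $a$.

In either case these sets form an antichain together with $S_0$, and $h-1$ of their vectors form a basis of $Z$ at $\mu$. Lemma 4 gives an exchange rule supported on $\mathcal L\cup\{S_0\}$ that is nonzero at $(S_0;\mu)$. Subtract a multiple of its value at $\mu$ from $g$ so as to make $g(S_0)=0$.

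After doing this for every such $S_0$, the remainder is supported on the antichain $\mathcal L$. Fix $h-1$ members of $\mathcal L$ whose vectors form a basis, and eliminate all other members in the same way. What is left is supported on this basis and has zero aggregate demand at $\mu$, so it is zero. The sum of the subtracted rules is the required $E$. ∎

We apply this to PS. Fix $B$, $q$ and $\varepsilon\in(0,1)$. For an integer $p\ge2$, let $h$ be the smallest even integer with $h\ge q+2p$, and let $M_0=\{p+1,\dots,p+q\}$. The net trade that leads from equal division of $M_0$ to PS on $M_0$ is described by
$$f(S;\nu)=\pi(S\cap M_0;\nu_{M_0})-\frac{|S\cap M_0|}{q}.$$
We have $|f|\le1$ and $\bar x(f(\cdot;\nu),\nu)=0$. Moreover, $f(S;\nu)=0$ unless $S$ *splits* $M_0$, meaning that it contains some but not all of $M_0$.

**Lemma 6.** *For every sufficiently large $p$, there are finitely many exchange rules $E_j$ avoiding $\mathcal P$, distributions $\mu_j\in\mathcal M(Y)$, and radii $\rho_j>0$, such that:*

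*(a) if $\|\nu-\mu_j\|\le2\rho_j$, then $|E_j(S;\nu)-f(S;\nu)|\le3h^{-3}$ for all $S\notin\mathcal P$;*

*(b) for every $\mu\in\mathcal M(Y)$, a uniformly random relabeling $\mu'$ of $\mu$ satisfies $\|\mu'-\mu_j\|<\rho_j$ for some $j$ with probability at least $1-\varepsilon$.*

*Proof.* Call $\mu\in\mathcal M(Y)$ *good* if it is spanning and
$$\sum_{S\in\mathcal P\setminus\{\emptyset,Y\}}\mu[S]\le\frac12,\qquad\sum_{S\in\mathcal P\text{ splitting }M_0}\mu[S]\le h^{-3}.\tag{4}$$

*Step 1: most relabelings are good.* We first show that each of the $2h$ families spans $Z$ before the members of $\mathcal P$ are removed. Fix $a\in Y$ and a nonzero $z\in Z$. Replacing $z$ by $-z$ if necessary, assume that $z_a$ is at most the median of the other $h-1$ coordinates. Let $S$ consist of $h/2$ objects other than $a$ with the largest coordinates.

Then $z_b\ge z_c$ for all $b\in S$ and $c\notin S$. Some inequality is strict, because $z$ is not constant. As $\mu$ has full support,
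$$\langle z,V_S(\mu)\rangle>0>\langle z,V_{Y\setminus S}(\mu)\rangle.$$
So $z$ is orthogonal to neither of the two families associated with $a$, and both span $Z$.

In a spanning family, a member whose removal destroys the spanning property belongs to every basis. There are at most $h-1$ such members in each family, and thus at most $2h^2$ in all. Each family contains exactly one member of $\mathcal P$. A random relabeling of $\mu$ therefore fails to be spanning with probability at most $4h^2/\binom h{h/2}$.

Under a random relabeling, the expectation of $\mu[S]$ is $1/\binom h{|S|}$. The first sum in (4) thus has expectation $O(1/h)$. The second has at most $2q$ terms, each with $p\le|S|\le h-p$, so its expectation is at most $2q2^{-p}$. By Markov's inequality, for large $p$ a random relabeling of any $\mu\in\mathcal M(Y)$ is good with probability at least $1-\varepsilon$.

*Step 2: an exchange rule for each good $\mu$.* Consider the following equation in $z\in Z$:
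$$z=\sum_{S\in\mathcal P\setminus\{\emptyset,Y\}}\big(f(S;\mu)+z(S)\big)V_S(\mu).$$
We have $\|V_S(\mu)\|\le2\mu[S]$ and $|z(S)|\le\|z\|/2$. By (4), the right side is a contraction with constant $1/2$, and its value at zero has norm at most $2h^{-3}$. So there is a solution with $\|z\|\le4h^{-3}$.

Put $g(S)=f(S;\mu)+z(S)$ for $S\notin\mathcal P$, and $g(S)=0$ for $S\in\mathcal P$. The function $S\mapsto z(S)$ has aggregate demand $z$, so the equation says exactly that $\bar x(g,\mu)=0$. Lemma 5 gives an exchange rule that avoids $\mathcal P$ and, at $\mu$, is within $2h^{-3}$ of $f$ outside $\mathcal P$. By continuity, it satisfies (a) for some radius $\rho_\mu>0$.

*Step 3: finitely many suffice.* For $\mu\in\mathcal M(Y)$, consider the distributions $\nu$ such that $\|\sigma\nu-\sigma\mu\|<\rho_{\sigma\mu}$ for every permutation $\sigma$ that makes $\sigma\mu$ good. They form an open neighborhood of $\mu$. Finitely many of these neighborhoods cover the compact set $\mathcal M(Y)$. Take as the $\mu_j$ all good relabelings of their centers. Step 1 gives (b). ∎

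### 4.3 Choosing an Exchange

Each $E_j$ is accurate near $\mu_j$, but may be very large elsewhere. We must decide when to use it, and the decision must itself be outsider-determined.

Let $X$ have $k\ge h$ objects. A *tuple* is a sequence $D=(d_1,\dots,d_h)$ of distinct objects of $X$. It identifies these objects with $Y$. We write $S_D=\{l:d_l\in S\}$, and $\nu_D\in\Delta(Y)$ for the induced distribution of rankings. Let $M_D=\{d_l:l\in M_0\}$.

Let $C_D$ be the set of rankings of $X$ that order $D$ as $d_1\succ\dots\succ d_h$ or in reverse. Agents with these rankings do not trade in any exchange on $D$ that avoids $\mathcal P$. We may therefore use their entire reports to choose the exchange. Define
$$d_D(\nu,\mu)=\sum_{\succ\in C_D}|\nu(\succ)-\mu(\succ)|.$$

These agents are a small and biased part of the population, so their reports can give a wrong picture of $\nu_D$. Given $\delta,\eta>0$, say that $D$ is *misled* at $\nu$ if some $\mu\in\mathcal M(X)$ satisfies
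$$d_D(\nu,\mu)<\eta\quad\text{and}\quad\|\nu_D-\mu_D\|>\delta.$$
The next lemma shows that few tuples are misled, whatever is reported. Its proof, in Appendix B, is the only place where we use analyticity of the noise.

**Lemma 7.** *For every $h\ge4$ and $\delta>0$, there are $r$, $k_0$ and $\eta>0$ such that the following holds for all $k\ge k_0$ and all $\nu\in\Delta(X)$. Conditional on the objects in any two given positions, a uniformly random tuple is misled with probability at most $rh^2/(k-2)$.*

### 4.4 The Mechanism

**Proposition 1.** *For all $B$, $q$ and $\varepsilon\in(0,1)$, there are $k$, $\eta>0$ and a regular menu rule $G$ on a $k$-element set $X$ with the following properties. The rule commutes with relabeling objects. If $\nu$ is within $\varepsilon\eta$ of $\mathcal M(X)$, then for every ranking $\succ$,*
$$\big\|x(G(\cdot;\nu),\succ)-\mathbb E_M\,x(\pi(\cdot;\nu_M),\succ_M)\big\|\le7\varepsilon,$$
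*where $M$ is a uniformly random $q$-element subset of $X$.*

*Proof.* We choose the constants in the following order.

1. Take $p$ large enough for Lemma 6 and so that $h^2(3h^{-3}+4^{3-p})\le\varepsilon/32$.
2. Put $\delta=\min_j\rho_j$ and $A=1+\max_{j,S,\nu}|E_j(S;\nu)|$.
3. Take $r$, $k_0$ and $\eta$ from Lemma 7.
4. Take $k\ge\max(k_0,h^2+2)$ with $Arh^4/(k-2)\le\varepsilon/32$.

For each tuple $D$ and index $j$, let
$$\psi_{D,j}(\nu)=\Big(1-\frac1\eta\inf\big\{d_D(\nu,\mu):\mu\in\mathcal M(X),\ \|\mu_D-\mu_j\|<\rho_j\big\}\Big)_+,$$
$$\lambda_{D,j}(\nu)=\frac{\psi_{D,j}(\nu)}{\max\{1,\sum_{j'}\psi_{D,j'}(\nu)\}},\qquad\lambda_D=\sum_j\lambda_{D,j}\le1.$$
These weights are continuous in $\nu$ and depend only on its values on $C_D$. With $D$ uniformly random, define
$$G(S;\nu)=\varepsilon G^0(S;\nu)+(1-\varepsilon)\Big(\frac{|S|}k+\mathbb E_D\sum_j\lambda_{D,j}(\nu)E_j(S_D;\nu_D)\Big).\tag{5}$$
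This function is continuous, commutes with relabeling, and takes the values $0$ at $\emptyset$ and $1$ at $X$.

*Market clearing.* The function $S\mapsto E_j(S_D;\nu_D)$ induces trades only in the objects of $D$, and they are the trades of $E_j$ under the restricted rankings. Their aggregate is zero. Hence $G$ clears the market.

*Dependence on outsiders.* Suppose $\nu$ and $\nu'$ agree on all rankings for which $S$ is not a top set. A top set restricts to a top set. So $\nu_D$ and $\nu'_D$ agree on all rankings for which $S_D$ is not a top set, and $E_j(S_D;\nu_D)=E_j(S_D;\nu'_D)$.

If $S_D\in\mathcal P$, this common value is zero. If $S_D\notin\mathcal P$, no ranking in $C_D$ has $S$ as a top set, so $\lambda_{D,j}(\nu)=\lambda_{D,j}(\nu')$. In both cases the corresponding term of (5) is unchanged.

*Marginals and curvatures.* Fix an arbitrary $\nu\in\Delta(X)$. Since $|S|/k=\mathbb E_D|S\cap M_D|/q$, the expression in parentheses in (5) equals $I(S)+\mathbb E_DR_D(S)$, where
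$$I(S)=\mathbb E_D\Big[\lambda_D\,\pi(S\cap M_D;\nu_{M_D})+(1-\lambda_D)\frac{|S\cap M_D|}q\Big],$$
$$R_D(S)=\sum_j\lambda_{D,j}\big(E_j(S_D;\nu_D)-f(S_D;\nu_D)\big).$$
The function $I$ is an average of menus, and so is a menu. It remains to control the error $R_D$.

Suppose $D$ is not misled and $\lambda_{D,j}>0$. Then some $\mu\in\mathcal M(X)$ has $d_D(\nu,\mu)<\eta$ and $\|\mu_D-\mu_j\|<\rho_j$. It follows that $\|\nu_D-\mu_j\|\le\delta+\rho_j\le2\rho_j$, and Lemma 6(a) applies. For every $D$ and $S$ we therefore have
$$|R_D(S)|\le3h^{-3}+\mathbf 1[S_D\in\mathcal P\text{ and splits }M_0]+A\,\mathbf 1[D\text{ is misled}].$$

Condition on the objects in any two positions. The middle event requires that $S$ contain the first $p$ entries of $D$ and none of the last $p$, or the reverse. At least $p-2$ entries at each end remain random. If they were drawn with replacement, each of the two patterns would have probability at most $\max_{0\le x\le1}(x(1-x))^{p-2}=4^{2-p}$. Drawing without replacement amounts to conditioning on no repetition, an event of probability at least $1/2$. So the middle event has probability at most $4^{3-p}$.

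Together with Lemma 7, this bounds the conditional expectation of $|R_D(S)|$, for every $S$, by
$$\beta=3h^{-3}+4^{3-p}+\frac{Arh^2}{k-2}\le\frac{\varepsilon}{16h^2}.$$

A curvature of $R_D$ in the objects $a,b$ vanishes unless both belong to $D$, which has probability at most $h^2/k^2$. A marginal in $a$ vanishes unless $a$ belongs to $D$, which has probability $h/k$. Conditioning on the positions of these objects, we find that the curvatures and marginals of $\mathbb E_DR_D$ are bounded in absolute value by
$$\frac{4\beta h^2}{k^2}\le\frac{\varepsilon}{4k^2}\qquad\text{and}\qquad\frac{2\beta h}k\le\frac{\varepsilon}{8k},\tag{6}$$
respectively. By (3), $G(\cdot;\nu)$ has positive marginals, and curvatures at least $\varepsilon/(4k^2)$. Thus $G$ is a regular menu rule.

*Approximation.* Suppose $\|\nu-\mu\|\le\varepsilon\eta$ with $\mu\in\mathcal M(X)$. A random tuple is a random set in a random order. By Lemma 6(b), for at least a fraction $1-\varepsilon$ of the tuples there is an index $j$ with $\|\mu_D-\mu_j\|<\rho_j$. For these tuples $\psi_{D,j}\ge1-\varepsilon$, and hence $\lambda_D\ge1-\varepsilon$. It follows that $\mathbb E_D(1-\lambda_D)\le2\varepsilon$.

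The lottery $x(I,\succ)$ is therefore within $4\varepsilon$ of $\mathbb E_M\,x(\pi(\cdot;\nu_M),\succ_M)$. By (6), the error term changes it by at most $\varepsilon/8$. Mixing with $G^0$ adds at most $2\varepsilon$ to the distance. ∎

*Proof of Theorem 2.* We may assume $\varepsilon<1$. Apply Proposition 1 with $\varepsilon/7$, and let $\varphi$ average the lotteries $P^X$ of Lemma 3 over all $k$-element sets $X\subseteq O$. Each object lies in a fraction $k/n$ of these sets, so the outcome is doubly stochastic. The mechanism is anonymous and neutral. The inequalities defining strategy-proofness and envy-freeness are preserved by averaging, so Lemma 3 gives both axioms at every profile for large $n$.

By (1), with probability at least $1-e^{-cn}$, every $\nu_X$ is close enough to $\mathcal M(X)$ for the approximation in Proposition 1 to apply. A random $q$-subset of a random $X$ is a random $q$-subset of $O$. Averaging over $X$ completes the proof. ∎

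## 5 Conclusion

Strategy-proofness and envy-freeness force large efficiency losses at some profiles, but they do not force them at typical ones. Both axioms can hold exactly, with every object assigned, while every agent's expected rank is a vanishing fraction of the market size with high probability.

Our results establish existence. The proof uses compactness and gives no explicit rate, and we do not expect the construction to be useful at practical market sizes. The guarantee concerns rank as a fraction of $n$, and does not give ex-post efficiency or a constant chance of a first choice. Nor do we characterize the Pareto frontier sought by Shende and Purohit (2023). A natural next question is quantitative. On uniformly random profiles RSD has expected average rank of order $\log n$. How close to this can a strategy-proof and envy-free mechanism come?

## Appendix A: Proof of Lemma 1

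The run-out times solve
$$\sum_\succ\nu(\succ)\Big(t_a-\max_{b\succ a}t_b\Big)_+=s_a\qquad\text{for all }a\in M.$$
Conversely, let $t\in[0,1]^M$ be any solution. At time $\tau$, let each agent eat her best object among those with $t_a>\tau$. The total amount of $a$ that is eaten is $s_a>0$. The rate at which it is eaten is nondecreasing on $[0,t_a)$, so it runs out exactly at $t_a$. This process is therefore the PS process, and the solution is unique.

The equations are continuous in $(t,\nu,s)$. The solution thus has a closed graph and takes values in a compact set, which implies continuity. ∎

## Appendix B: Proof of Lemma 7

Call a family of tuples a *sunflower* if they have the same objects $a,b$ in two given positions and are otherwise pairwise disjoint. We find $r$, $k_0$ and $\eta$ such that no sunflower consists of $r$ misled tuples.

This implies the lemma. Given $a,b$ and their positions, take a maximal sunflower of misled tuples. It contains fewer than $rh$ objects besides $a$ and $b$. By maximality, every misled tuple with $a,b$ in these positions contains one of those objects. A random tuple does so with conditional probability at most $rh^2/(k-2)$.

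*Step 1: a large sunflower sees almost all rankings.* Choose $L\ge1$ such that, for all $u_a,u_b\in[-B,B]$, the scores satisfy $|v_a|,|v_b|\le L$ and $|v_a-v_b|\ge1/L$ with probability at least $1-\delta/8$.

Fix the utilities and condition on such scores $v_a,v_b$. For a sunflower $D_1,\dots,D_r$, the events $C_{D_i}$ are now independent. One of the two orders allowed by $C_{D_i}$ agrees with the order of $v_a$ and $v_b$. That order occurs if the other scores fall in suitable disjoint intervals of length $1/(hL)$ within $[-L-1,L+1]$. The noise density is bounded below on compact sets, so each event has conditional probability at least some $\alpha>0$ that depends only on $F,B,h,L$.

Choose $r$ with $(1-\alpha)^r\le\delta/8$. Then every sunflower of size $r$ satisfies
$$\mu(C_{D_1}\cup\dots\cup C_{D_r})\ge1-\delta/4\qquad\text{for all }\mu\in\mathcal M(X).\tag{7}$$

Suppose that no $k_0$ and $\eta$ work for this $r$. Then there is a sequence of instances with $k\to\infty$ and $\eta\to0$. Each has a distribution $\nu$, a sunflower $D_1,\dots,D_r$, and distributions $\mu^1,\dots,\mu^r\in\mathcal M(X)$ such that
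$$d_{D_i}(\nu,\mu^i)<\eta\quad\text{and}\quad\|\nu_{D_i}-\mu^i_{D_i}\|>\delta\qquad\text{for all }i.\tag{8}$$
By passing to a subsequence and renaming objects, we may assume that the tuples are the same in all instances. Let $W$ be their union. For a ranking of $X$, define $y\in[0,1]^W$ by letting $y_o$ be the fraction of $X$ ranked below $o$.

*Step 2: along a subsequence, the law of $y$ under each $\mu^i$ converges weakly to a law with a real-analytic density on $(0,1)^W$.*

A ranking from $\mu^i$ is generated by drawing $u\in[-B,B]^X$ from some distribution and adding independent noise. Let $\omega$ be the empirical distribution of the coordinates of $u$, and put
$$F_\omega(x)=\int F(x-s)\,d\omega(s).$$
Given $u$ and $\xi_o$, the variable $y_o$ has mean within $1/k$ of $F_\omega(u_o+\xi_o)$, and variance at most $1/k$.

The pair $(u_W,\omega)$ ranges over a fixed compact metric space, where $\omega$ carries the weak topology. Along a subsequence, its law converges to some $\Lambda$. The law of $y$ then converges to that of $(F_\omega(u_o+\xi_o))_{o\in W}$, where $(u_W,\omega)\sim\Lambda$ and the noise is independent. On $(0,1)^W$, the distribution function of this limit is
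$$\int\prod_{o\in W}F\big(F_\omega^{-1}(y_o)-u_o\big)\,d\Lambda(u_W,\omega).\tag{9}$$

To see that (9) is analytic, fix $y_0\in(0,1)$ and put $x_0=F^{-1}(y_0)$. For every $\omega$, the point $F_\omega^{-1}(y_0)$ lies within $B$ of $x_0$. The function $F$ has a bounded holomorphic extension to a complex neighborhood of $[x_0-2B,x_0+2B]$, and $F'$ is bounded below by a positive constant on that interval.

Hence the functions $F_\omega$ are holomorphic and uniformly bounded on discs of a common radius about $F_\omega^{-1}(y_0)$, and their derivatives at the centers are uniformly bounded away from zero. By Cauchy's estimates and the inverse function theorem, their inverses extend holomorphically to a common disc about $y_0$, with a common Lipschitz constant. On a smaller common disc, the functions $F(F_\omega^{-1}(\cdot)-u_o)$ are holomorphic and uniformly bounded.

Near each point of $(0,1)^W$, (9) is thus an average of uniformly bounded holomorphic functions. It is therefore analytic, and so is the density obtained by differentiating it.

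*Step 3: the limits coincide.* Let $\Omega\subseteq(0,1)^W$ consist of the vectors that are strictly decreasing along every $D_i$. This set is open. It is nonempty because each object occupies the same position in all tuples that contain it.

For an open box $Q\subseteq\Omega$, the event $\{y\in Q\}$ is contained in every $C_{D_i}$. By (8), its probabilities under the different $\mu^i$ differ by at most $2\eta$. So the $r$ limit densities agree on $\Omega$. They are analytic on the connected set $(0,1)^W$, and hence agree everywhere.

The ranking of $W$ is determined by $y$, and ties have probability zero in the limit. Therefore all the restrictions $\mu^i_W$ converge to the same $\mu^*\in\Delta(W)$. Let $\nu^*$ be a limit point of $\nu_W$. By (8), $\nu^*$ and $\mu^*$ agree on every ranking of $W$ that orders some $D_i$ monotonically. By (7), these rankings have mass at least $1-\delta/4$. Thus $\|\nu^*-\mu^*\|\le\delta/2$, which contradicts the second inequality in (8). ∎

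## Appendix C: Proofs of Corollaries 2 and 3

*Proof of Corollary 2.* Dividing the scores by $\sigma$ gives a $(T/\sigma)$-bounded market. By Theorem 2, it suffices to prove the claim for $\mathrm{PS}^q$, for some fixed $q$ and with $\varepsilon/2$ in place of $\varepsilon$.

Call an agent *consistent* on $M$ if she orders objects of different types in $M$ according to her ranking of the types. If all agents are consistent, the eating process on $M$, aggregated by type, is the eating process on the types with supplies equal to their shares in $M$. For large $q$, these shares are close to $1/T$ for most $M$. By Lemma 1 and uniform continuity, we can choose $q$ so that the resulting lotteries over types, averaged over $M$, are within $\varepsilon/4$ of the target lotteries. This choice is uniform over the agents' rankings of the types.

Now fix $\zeta>0$. For all sufficiently small $\sigma$, each agent is inconsistent on each $M$ with probability at most $\zeta$. By Hoeffding's inequality and the bounded differences inequality, with probability tending to one:

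- on every $M$, at most a fraction $2\zeta$ of the agents are inconsistent;
- every agent is inconsistent on at most a fraction $2\zeta$ of the sets $M$.

Replacing the inconsistent rankings by consistent ones moves each $\nu_M$ by at most $4\zeta$. By Lemma 1 and (2), for small $\zeta$ this changes each agent's average lottery by at most $\varepsilon/4$. ∎

*Proof of Corollary 3.* Fix $q$ and $\varepsilon\in(0,1)$, and take $k$, $\eta$ and $G$ from Proposition 1 with $B=1$. The uniform distribution over rankings belongs to $\mathcal M(X)$.

Sort the objects by common value and cut them into consecutive blocks of size $k$. Give each agent the lottery $P^X_i$ of each block $X$ with weight $k/n$, and a share $1/n$ of each of the fewer than $k$ remaining objects. By Lemma 3, for large $n$ this is a strategy-proof and envy-free mechanism.

For any $\zeta>0$, the common values vary by at most $\zeta$ within all but $1/\zeta$ blocks. On such a block, an agent's ranking coincides with the order of her shocks with probability tending to one as $\zeta\to0$. This holds uniformly over the blocks, because $U$ is continuous on a compact set and strictly increasing in the shock.

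Let $\zeta=n^{-1/2}$. Then, uniformly over all but $o(n)$ blocks, $\nu_X$ converges in probability to the uniform distribution. Under the uniform distribution all PS run-out times equal one. By Proposition 1 and Lemma 1, with probability tending to one, an agent's lottery on such a block is within $7\varepsilon+o(1)$ of the lottery that gives her the object with the largest shock in a random $q$-subset.

Every object is fully assigned, so the shortfall from the upper bound equals
$$\frac1n\sum_{i,a}P_{ia}\big(U(w_a,1)-U(w_a,\xi_{ia})\big).$$
Put $H(x)=\max_w\big(U(w,1)-U(w,x)\big)$, which is continuous with $H(1)=0$. The expected shortfall is at most
$$\mathbb E\,H\big(\max(\xi_1,\dots,\xi_q)\big)+7\varepsilon H(0)+o(1).$$
Letting $q\to\infty$ and $\varepsilon\to0$ sufficiently slowly with $n$ completes the proof. ∎
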